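# Uniqueness of tangent cones up to codimension three for area-minimizing currents mod$(q)$ and stationary varifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $m$-dimensional area-minimizing current mod$(q)$, in any codimension, has a unique tangent cone at every interior point outside a set of Hausdorff dimension at most $m-3$. If $m=2$, uniqueness holds at every interior point. The same is true for every integral varifold with bounded mean curvature. The main step is a Łojasiewicz inequality near an arbitrary stationary integral cone with $m-2$ directions of invariance.

## 1. Introduction and main results

Let $T$ be an $m$-dimensional area-minimizing current mod$(q)$; see [DHMS] for the definitions. De Lellis, Minter and Skorobogatova [DMS2, Theorem 1.1] proved that its interior singular set is the union of a $C^{1,\beta}$ submanifold of dimension $m-1$ and a countably $(m-2)$-rectifiable set. They proved uniqueness of the tangent cone wherever some tangent cone has an $(m-1)$-dimensional spine. They also proved it at $\mathcal H^{m-2}$-a.e. point where some tangent cone is a plane, or a union of planes meeting in an $(m-2)$-dimensional subspace.

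They left open whether uniqueness holds at $\mathcal H^{m-2}$-a.e. singular point. We show that it does, and that the exceptional set is smaller by a full dimension.

**Theorem 1.1.** *Let $m,q\ge2$, let $\Sigma\subset\mathbb R^{m+n}$ be a complete embedded $C^{3,\alpha_0}$ submanifold, and let $U$ be open. Let $T$ be an $m$-dimensional area-minimizing current mod$(q)$ in $\Sigma\cap U$ with no boundary mod$(q)$ in $U$. Then there is a set $Z$ such that*

* *(a) $\dim_{\mathcal H}Z\le m-3$ if $m\geq 3$, and $Z=\emptyset$ if $m=2$;*
* *(b) $T$ has a unique tangent cone, as a flat chain mod$(q)$, at every point of $\operatorname{spt}^q(T)\cap U\setminus Z$.*

Theorem 1.1 follows from a statement which does not involve minimality.

**Theorem 1.2.** *Let $V$ be an integral $m$-varifold, $m\geq 2$, in an open subset of $\mathbb R^{m+n}$, whose first variation is given by a locally bounded mean curvature $H$. There is a set $Z$ as in (a) such that for every $p\in\operatorname{spt}\|V\|\setminus Z$ there is $\alpha>0$ with*
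$$\frac{\|V\|(B_r(p))}{\omega_mr^m}-\Theta(V,p)=O(|\log r|^{-1-\alpha}),\qquad \int_{B_r(p)}\frac{|(X-p)^\perp|}{|X-p|^{m+1}}\,d\|V\|<\infty \tag{1.1}$$
*for small $r$. At every such point the tangent cone is unique.*

For stationary varifolds, uniqueness at every point was known for $m=1$ [AA]. For $m=2$ it was known for area-minimizing integral currents [Wh1], for minimizers mod$(3)$ in $\mathbb R^3$ [Ta], and for Almgren minimal sets under David's full length condition [Da].

In higher dimensions, Simon introduced Łojasiewicz inequalities to treat multiplicity one cones with smooth link [Si1], and then cylindrical cones in multiplicity one classes [Si2]. A recent inequality of this type for certain immersed links is in [Li]. For area-minimizing integral currents, uniqueness at $\mathcal H^{m-2}$-a.e. point is due to [DMS1] and [KW]. For stationary varifolds, [NV] gives uniqueness of the spine at almost every point of each stratum.

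To our knowledge the following consequences are also new.

**Corollary 1.3.**

* *(i) Two-dimensional stationary integral varifolds have unique tangent cones at every point. In particular, so do two-dimensional Almgren minimal sets in any codimension.*
* *(ii) Theorem 1.1 holds for area-minimizing integral currents.*
* *(iii) The lengths of stationary integral geodesic nets in a given round sphere form a closed discrete set.*

For $m\ge3$ we do not know whether $Z$ can be taken empty. The exponent $\alpha$ is not explicit.

**Remark 1.4.** It is noted in [DMS2] that $\mathcal H^{m-2}$-a.e. uniqueness would follow if every minimizing cone with an $(m-2)$-dimensional spine were a union of planes. This is false in general.

Let $C_1=Y\times\mathbb R\subset\mathbb R^3$ be the triple junction, which is minimizing mod$(3)$, and let $C_2$ be the orthogonal plane in $\mathbb R^5=\mathbb R^3\times\mathbb R^2$. On any $2$-plane, the Jacobians of the two coordinate projections add up to at most $1$. Projecting a competitor on both factors, as in [Mo], shows that $C_1+C_2$ is minimizing mod$(3)$. Hence so is $(C_1+C_2)\times\mathbb R^{m-2}$. Our proof uses no classification of cones.

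### 1.1. Structure of article

Part 1 proves the Łojasiewicz inequality, Theorem 2.1, in three steps.

* In Section 3 we average cross-sections of an almost cylindrical varifold. This gives $1$-varifolds in a sphere which are almost stationary and almost integral. Integrality comes from a variant of Allard's strong constancy lemma [Al2].
* In Section 4 we show that these $1$-varifolds have bounded complexity at the relevant resolution. For exactly stationary nets, bounds on the number of vertices are proved in [FGKN] in the plane, and by Bosch [Bo] near a line with multiplicity. Like [Bo], we use the conserved total force and a collision functional. Our functional is modelled on the interaction Morawetz estimate [CKSTT].
* In Section 5 we express the length, up to a small error, as an analytic function of finitely many parameters. We then apply resolution of singularities.

Part 2 deduces the main results by a covering argument in the manner of Cheeger and Naber [CN].

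### 1.2. Notation

We use the monotonicity formula and the rectifiability and compactness theorems of [Al1] freely. We may assume $n\ge1$.

| Symbol | Meaning |
|---|---|
| $X=(y,x)$ | point of $\mathbb R^{m-2}\times\mathbb R^{n+2}$; $e_1,\dots,e_{m-2}$ span the first factor |
| $\mathbb S$, $w$, $t$ | the unit sphere of $\mathbb R^{n+2}$, a point of it, a unit tangent vector at $w$ |
| $\partial_t\varphi=\dot\varphi$ | derivative of $\varphi$ in the direction $t$ |
| $\mathcal DW(Y)$ | first variation $\int t\cdot\partial_tY\,dW$ of a $1$-varifold $W$ in $\mathbb S$ |
| $a\wedge b$ | the skew matrix $x\mapsto(a\cdot x)b-(b\cdot x)a$; for skew $A$, $(a\wedge b)\cdot A=Aa\cdot b$ |
| $P$, $J_P$ | an oriented $2$-plane (or the projection on it), and its unit bivector |
| $s_P$, $u_P$ | the polar angle of $Pw$, and $P^\perp w$ |
| $aI$ | the interval concentric with $I$ and $a$ times as long |

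The *tilt* $\xi_P\geq 0$ is defined by $\xi_P^2=|P^\perp w|^2+|P^\perp t|^2$. The component of $J_Pw$ orthogonal to $t$ has length at most $\xi_P$. Where $|u_P|\le\frac12$,
$$\dot s_P=\frac{J_Pw\cdot t}{|Pw|^2},\qquad \dot s_P\,(J_Pw\cdot t)=1+O(\xi_P^2). \tag{1.2}$$

# Part 1. A Łojasiewicz inequality near $(m-2)$-invariant cones

## 2. Preliminaries

### 2.1. Main inequality

Fix a smooth function $\phi$ on $[0,\infty)$ with $\phi'<0$ on $[0,1)$, $\phi=0$ on $[1,\infty)$ and $\int_{\mathbb R^m}\phi(|X|^2)\,dX=1$. Put
$$\Theta(V,p,r)=r^{-m}\int\phi(|X-p|^2/r^2)\,d\|V\|.$$

**Theorem 2.1.** *For every $\theta>0$ there are $\alpha,\varepsilon_*\in(0,1)$, depending on $m,n,\theta$, with the following property. Let $V$ be an integral $m$-varifold in $B_{10}$ with $\|V\|(B_{10})\le(\theta+1)\omega_m10^m$ and $|\Theta(V,0,1)-\theta|\le\varepsilon_*$. If $0<\delta\le\varepsilon_*$ and*
$$\|H\|_\infty+\int_{B_{10}}\Big(|X^\perp|^2+\sum_{i=1}^{m-2}|e_i^\perp|^2\Big)d\|V\|\le\delta^2,$$
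*then $|\Theta(V,0,1)-\theta|\le\delta^{1+\alpha}$.*

We argue by contradiction. Throughout Part 1, $V_k$ and $\delta_k\to0$ satisfy the hypotheses, with
$$\Theta(V_k,0,1)\to\theta,\qquad|\Theta(V_k,0,1)-\theta|>\delta_k^{1+1/k}. \tag{2.1}$$
We omit the index $k$, take $k$ large, and pass to subsequences freely. The words "bounded" and "boundedly many", and the symbols $\lesssim$, $\approx$, $O(\cdot)$, $c$, $C$, refer to constants independent of $k$. Set
$$\lambda=\delta^{-2/k}|\log\delta|^2,\qquad\eta=\delta/\lambda.$$
Then $\lambda\to\infty$, $\lambda=\delta^{-o(1)}$ and $\eta|\log\delta|=o(\delta^{1+1/k})$. Thus we can afford an error $O(\eta)$ at each dyadic scale between $\eta$ and $1$.

### 2.2. Coordinates

Put $z=(y,|x|^2/2)\in\mathbb R^{m-1}$ and $w=x/|x|$. We work in the region $|z-(0,\frac12)|<\frac14$. There the function
$$\tau=|H|+|w^\perp|^2+\sum_i|e_i^\perp|^2$$
has integral $O(\delta^2)$. The coordinate fields of $z$ are $E_i=e_i$ for $i\leq m-2$, and $E_{m-1}=x/|x|^2$. They have normal part $O(\sqrt\tau)$ and tangential divergence $O(\tau)$. Testing the first variation with $FE_i$ gives, for compactly supported Lipschitz $F(z,w)$,
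$$\Big|\int\partial_{z_i}F\,d\|V\|\Big|\lesssim\int\big(|\nabla_wF|\sqrt\tau+(|\nabla_zF|+|F|)\tau\big)\,d\|V\|. \tag{2.2}$$

By the maximal theorem we can fix $z_0\in B_{1/100}((0,\frac12))$ such that, for all $\rho\le\frac1{10}$,
$$\int_{\{|z-z_0|<\rho\}}(1+\delta^{-2}\tau)\,d\|V\|\lesssim\rho^{m-1}. \tag{2.3}$$

Let $\Psi_*(z)$ be a fixed smooth bump of integral one supported in our region. Then
$$2\pi\,\Theta(V,0,1)=\int\Psi_*\,d\|V\|+O(\delta^2). \tag{2.4}$$
Indeed, $2\pi\phi(|X|^2)-\Psi_*$ is a smooth function of $z$ with zero integral on $\{z_{m-1}\ge0\}$. Hence it equals $\operatorname{div}_zY$, where $Y$ is smooth, is supported in $B_{9}$, and has $Y_{m-1}=0$ on $\{z_{m-1}=0\}$. The field $\sum_i Y_iE_i$ is smooth across $\{x=0\}$. Its tangential divergence is $\operatorname{div}_zY+O(|x^\perp|^2+\sum|e_i^\perp|^2)$, which gives (2.4).

### 2.3. Two lemmas

**Lemma 2.2.** *Let $a\in L^1(B_2)$ be integer valued, where $B_2\subset\mathbb R^m$. Suppose that $|\int a\nabla\varphi|\le e\|\varphi\|_{C^1}$ for all $\varphi\in C^1_c(B_2)$. If $\kappa\in C_c^\infty(B_1)$ has integral one, then $\operatorname{dist}(\int\kappa a,\mathbb Z)\le C(\kappa)e$.*

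*Proof.* Write $\nabla a=\operatorname{div}Z+Z_0$, with measures $Z,Z_0$ of mass $O(e)$. Let $a_1$ be the Newtonian potential of $\operatorname{div}\operatorname{div}Z+\operatorname{div}Z_0$. Then $a-a_1$ is harmonic in $B_2$, and its gradient is $O(e)$ against fixed test functions. So $a-a_1=a_0+O(e)$ on $B_1$, for a constant $a_0$.

The weak $L^1$ Calderón–Zygmund estimate, applied to mollifications, gives $|a_1|\lesssim e$ on half of $B_1$. Thus $a_0$ is within $O(e)$ of an integer. Finally, $\int\kappa a_1=O(e)$. ∎

**Lemma 2.3.** *Let $x_k\to x_\infty$ in a real analytic manifold. Let $f,g_1,\dots,g_l$ be analytic near $x_\infty$, with $f(x_\infty)=0\ne f(x_k)$. Along a subsequence there are $c\in(0,1]$ and tangent vectors $v_k$ at $x_k$ with*
$$Df(v_k)=f(x_k),\qquad|v_k|\lesssim|f(x_k)|^c,\qquad|Dg_i(v_k)|\lesssim|g_i(x_k)|.$$

*Proof.* Discard the $g_i$ which vanish identically. By Hironaka's theorem [BM, Section 4], there is a proper surjective analytic map $\pi$ from a manifold onto a neighborhood of $x_\infty$ such that $(f\prod g_i)\circ\pi$ is locally a monomial times a nonvanishing function. The same then holds for each factor.

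Lift $x_k$ to a convergent sequence $y_k$, and take such coordinates centered at its limit. The monomial of $f\circ\pi$ contains a variable $y^j$ with $|y^j_k|\lesssim|f(x_k)|^c$. The image of $y^j\partial_{y^j}$, multiplied by a bounded factor, is the required vector. ∎

## 3. Averaged cross-sections

Put $h_R=\delta^{3/5}R^{1/2}$. We call $(R,h)$ *admissible* if $\eta\le R\le1$ and $h=h_R$, or if $\delta^{5/6}\le R\le1$ and $h=\max\{h_R,\eta\}$. We write $r=R/\lambda$, so that $h/r\to0$. Define
$$K=\{w(X):X\in\operatorname{spt}\|V\|,\ |z(X)-z_0|\le20h\}.$$
Let $N=N(h)$ and $N^-$ be the open neighborhoods of $K$ in $\mathbb S$ of radii $10h$ and $5h$. They increase with $h$. Let $\zeta$ be a cutoff supported in $N$, equal to $1$ on $N^-$, with $|\nabla\zeta|\lesssim1/h$. Put $\|Y\|_h=\sup_N(|Y|+h|\nabla Y|)$.

A *cluster* in an open set $O\subset\mathbb S$ is a union of connected components of $N\cap O$.

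**Proposition 3.1.** *For each admissible pair there is a $1$-varifold $W$ in $\mathbb S$, with weight $\mu$ supported within distance $h$ of $K$, which satisfies the following with uniform constants.*

**(W1)** *$\mu(B_\rho(p))\lesssim\rho$ for $h\le\rho\lesssim R$, and $\mu(B_h(p))\gtrsim h$ for $p\in K$.*

**(W2)** *If $Y^\perp$ denotes the component of $Y$ orthogonal to $t$, then*
$$|\mathcal DW(Y)|\lesssim\frac{\delta\lambda}R\|Y^\perp\|_{L^2(W)}+\frac{\delta^{21/20}}R\|Y\|_h.$$

**(W3)** *Let $\mathcal C$ be a cluster in $\{s_P\in I\}$ contained in $\{|u_P|\le b\}$, where $\ell=|I|\lesssim R$ and $h\le b\le\ell/1000$. Then $\int\xi_P^2\,dW\lesssim b^2/\ell+\eta$ on the part of $\mathcal C$ over $\frac9{10}I$. Moreover there is an integer $Q$ such that, for $\varphi$ supported in $\frac9{10}I$,*
$$\Big|\int_{\mathcal C}\varphi(s_P)\,d\mu-Q\int\varphi\Big|\lesssim(b^2/\ell+\eta)\|\varphi\|_\infty.$$

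**(W4)** *Let $\mu,\mu'$ correspond to $(R,h_R)$ and $(R/2,h_{R/2})$. If $\varphi$ is supported in a ball of radius $O(R)$, then*
$$\Big|\int\varphi\,d(\mu-\mu')\Big|\lesssim\eta\Big(\|\varphi\|_\infty+R\sup_{N^-(h_R)}|\nabla\varphi|+\delta^{2/5}R\|\nabla\varphi\|_\infty\Big).$$

**(W5)** *For $R=1$, the total mass $L=\mu(\mathbb S)$ equals $2\pi\Theta(V,0,1)+O(\eta)$.*

*Proof.* **Step 1: construction.** We average only over cross-sections which resemble the one at $z_0$. Cover $\mathbb S$ by balls $B_h(p_l)$ with bounded overlap. For Lipschitz $\varphi(z,w)$ vanishing when $|z|\ge30h$, put
$$\|\varphi\|_*^2=\sum_l\ \sup_{z,\ w\in B_h(p_l)}(|\varphi|^2+h^2|\nabla\varphi|^2),\qquad\mathsf U_z(\varphi)=h^{-m}\int\varphi(z(X)-z,w(X))\,d\|V\|.$$
Define
$$\Delta(z)=\sup_{\|\varphi\|_*\le1}|\mathsf U_z(\varphi)-\mathsf U_{z_0}(\varphi)|,\qquad\tau_z=h^{1-m}\int_{\{|z(X)-z|<40h\}}\tau\,d\|V\|.$$
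Boxes of size $h$ have mass $O(h^m)$. So (2.2) and the Cauchy–Schwarz inequality give $|\nabla\Delta|\lesssim h^{-3/2}\tau_z^{1/2}$. By (2.3), the averages of $\tau_z$ on balls centered at $z_0$ are $O(\delta^2)$. Since $\Delta(z_0)=0$, Poincaré's inequality on dyadic balls yields
$$r^{1-m}\int_{B_{3r}(z_0)}\Delta^2\lesssim\delta^2r^2h^{-3}\le\delta^{1/5}. \tag{3.1}$$
Call $z$ *good* if $\Delta(z)\le1/\lambda$. By (3.1), $\Delta\le1/(2\lambda)$ on all but a fraction $o(1)$ of $B_{3r}(z_0)$.

Suppose that $\operatorname{spt}\|V\|$ contains $l$ points with $|z(X)-z|\le10h$, whose $w$-coordinates are $h$-separated and at distance at least $h$ from $K$. Testing with a sum of bumps and using monotonicity gives $\Delta(z)^2\gtrsim l$. Hence there are no such points if $z$ is good. Moreover, by (3.1),
$$r^{1-m}\|V\|\big(\{|z-z_0|<2r,\ w\notin N^-\}\big)\lesssim\delta^2r^2h^{-2}\le\delta^{4/5}R. \tag{3.2}$$

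Let $\beta$ be a bump on the unit ball, positive on $B_{1/2}$. Let $\chi$ be a cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$\psi(z)=c_0\,r^{1-m}\beta^2\Big(\frac{z-z_0}r\Big)\chi(\lambda\Delta(z)),\qquad\Psi=\kappa_h*\psi.$$
Here $c_0\approx1$ makes $\int\psi=1$, and $\kappa$ is a mollifier supported in $B_3$ and positive on $B_2$. At a.e. $X$ choose measurably a unit vector $t$ in the tangent plane $\Pi$ of $V$ which is orthogonal to $w$ and to all $e_i$. Define $W$ as the image of $\Psi\|V\|$ under $X\mapsto(w,\pm t)$.

**Step 2: (W1).** We claim that
$$r^{1-m}\|V\|\big(\{|z-z_0|<2r,\ w\in B_\rho(p)\}\big)\lesssim\rho\qquad(h\le\rho\lesssim R). \tag{3.3}$$
For $\rho\le r$, cover the set by balls of radius $\rho$. For $r\le\rho\le\frac1{100}$ we have $\rho\lesssim\lambda r$. Write the difference of normalized bumps in $z$ at scales $r$ and $\rho$ as a divergence, multiply by a bump in $w$ at scale $\rho$, and apply (2.2). The two averages differ by $O(\lambda^C(\delta\sqrt\rho+\delta^2))=o(\rho)$, and the one at scale $\rho$ is $O(\rho)$. Larger radii follow by covering.

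If $p\in K$, there is a point $(z_0+d,p)$ of the support with $|d|\le20h$. Whenever $z-d$ is good, the box of radius $h$ about $(z,p)$ has mass $\gtrsim h^m$. Integrating against $\psi$ gives the lower bound.

**Step 3: (W2).** Test $V$ with $\Psi(z)|x|Y(w)$. The tangential divergence of $|x|Y(w)$ is the contraction of $\nabla^{\mathbb S}Y$ with the compression of $\Pi$ to $T_w\mathbb S$. This compression is $t\otimes t$ plus a nonnegative matrix of trace at most $\tau$. Also $\nabla\Psi\cdot Y=0$, and the normal part of $\nabla\Psi$ is orthogonal to $t$. Therefore
$$|\mathcal DW(Y)|\lesssim\delta^2\|Y\|_{C^1(N)}+\int|\nabla\Psi|\sqrt\tau\,|Y^\perp|\,d\|V\|.$$
The first term is acceptable because $\delta^2/h\le\delta^{21/20}/R$.

The part of $\nabla\Psi$ coming from $\nabla\beta^2$ is $O(r^{-1}r^{(1-m)/2}\Psi^{1/2})$. It contributes $O(\delta r^{-1}\|Y^\perp\|_{L^2(W)})$.

For the part coming from $\nabla\Delta$, note that $K$ is covered by $O(1/h)$ balls of radius $h$, by (2.3) and monotonicity. So $\int\kappa_h(\cdot-z)\,d\|V\|\lesssim1$ for good $z$. This part therefore contributes at most
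$$C\lambda r^{1-m}\|Y\|_h\int_{B_r(z_0)}|\nabla\Delta|\,\tau_z^{1/2}\lesssim\lambda\delta^2h^{-3/2}\|Y\|_h\le\frac{\delta^{21/20}}{R}\|Y\|_h.$$
This proves (W2). Taking $Y=\varphi J_Pw$ and $E=\int_{\operatorname{spt}\varphi}\xi_P^2\,dW$, we obtain
$$\Big|\int\dot\varphi\,(J_Pw\cdot t)\,dW\Big|\lesssim\frac{\delta\lambda\sqrt E+\delta^{21/20}}R\|\varphi\|_h\lesssim\frac{E+\eta}R\|\varphi\|_h. \tag{3.4}$$
These estimates apply to each cluster in $O$ separately, for test fields compactly supported in $O$.

**Step 4: (W3).** Use $Y=\varphi(s_P)^2\,\nabla(|u_P|^2/2)$ on $\mathcal C$, with a cutoff $\varphi$. The Hessian of $|u_P|^2/2$ in the direction $t$ is $|P^\perp t|^2-|u_P|^2$. So (W1), (W2) and absorption give the tilt bound, even over $\frac{19}{20}I$. The same proof applies to the varifold $W^+$ defined with a mollifier supported in $B_9$ and positive on $\overline B_8$.

Choose $s_*\in\frac12I$ so that, on $\mathcal C\cap\{|s_P-s_*|<50h\}$, the mass of $W$ is $O(h)$ and the integral of $\xi_P^2+\tau$ with the weight of $W^+$ is $O(h(b^2/\ell+\eta)/\ell)$. Let $\kappa^1_h$ be a mollifier on $(-h,h)$. Put
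$$a(z)=\int\kappa_h(z(X)-z)\,\kappa_h^1(s_P-s_*)\,\zeta\mathbf 1_{\mathcal C}\,d\|V\|.$$
By the lower bound in (W1), $\mathcal C\cap\{|s_P-s_*|<h\}$ is covered by boundedly many balls of radius $h$. So $a(z)=\mathsf U_z(\varphi)$ for a function with $\|\varphi\|_*\lesssim1$. Hence $|a(z)-a(z_0)|\lesssim1/\lambda$ for good $z$.

Let $z$ be good. Over the ball of radius $8h$ about $(z,s_*)$, the part $V'$ of $V$ with $w\in\mathcal C$ is separated from the rest of $V$. The map $(z,s_P)$ has Jacobian $1+O(\xi_P^2+\tau)$ on $V'$, and its multiplicity function is integer valued. Testing $V'$ with $\varphi E_i$ and $\varphi J_Px$, where $\varphi=\varphi(z,s_P)$, gives
$$\Big|\int\partial_l\varphi\,d\|V'\|\Big|\lesssim\int(|\nabla\varphi|+|\varphi|)(\xi_P^2+\tau)\,d\|V'\|$$
for each of the $m$ partial derivatives. Lemma 2.2 yields
$$\operatorname{dist}(a(z),\mathbb Z)\lesssim h^{-m}\int(\xi_P^2+\tau)\,d\|V'\|.$$
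If $Q$ is an integer nearest to $a(z_0)$, then $|a(z)-Q|\le2\operatorname{dist}(a(z),\mathbb Z)$ for good $z$. Integrating against $\psi$,
$$\int_{\mathcal C}\kappa^1_h(s_P-s_*)\,d\mu=Q+O(b^2/\ell^2+\eta/\ell).$$
To conclude, apply (3.4) and (1.2) to the compactly supported primitive of $\varphi-(\int\varphi)\,\kappa_h^1(\cdot-s_*)$.

**Step 5: (W4) and (W5).** Iterated integration gives $\Psi-\Psi'=\operatorname{div}Y$, with $Y$ supported in $B_{2r}(z_0)$, $|Y|\lesssim r^{2-m}$ and $|\nabla Y|\lesssim r^{2-m}/h$. Apply (2.2) to $Y_i\varphi$, using (3.3) on $N^-$ and (3.2) outside it. The result is at most a constant times
$$r\delta\sqrt R\,\Big(\sup_{N^-}|\nabla\varphi|+\delta^{2/5}\|\nabla\varphi\|_\infty\Big)+\frac rh\delta^2\|\varphi\|_\infty.$$
Since $r\delta=\eta R$, this proves (W4). In the same way $\int(\Psi-\Psi_*)\,d\|V\|=O(\lambda^C\delta^2/h_1)$ for $R=1$. With (2.4) this gives (W5). ∎

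We record a consequence. In the setting of (W3), let $\chi$ pass from $0$ to $1$ along $\mathcal C$ over $\frac9{10}I$, with $|\nabla\chi|\lesssim1/\ell$ and $\ell\geq\eta$. By (W3), (3.4) and the Cauchy–Schwarz inequality, the *flux* $\omega=\int_{\mathcal C}\dot\chi\;w\wedge t\,dW$ satisfies
$$\omega\cdot J_P=Q+O(\varkappa^2),\qquad|\omega-QJ_P|\lesssim\varkappa,\qquad\text{where }\varkappa^2=\frac{b^2}{\ell^2}+\frac\eta\ell. \tag{3.5}$$

## 4. Structure of the cross-sections

A plane $P$ *fits* a set at scale $\rho$ if, on that set,
$$|u_P|\lesssim\sqrt{\eta/\rho},\qquad\operatorname{osc}u_P\lesssim\sqrt{\eta\rho}.$$
For $p\in N$, let $N[p,\rho]$ be the component of $N\cap B_\rho(p)$ containing $p$. This section proves the following.

**Proposition 4.1.** *There are a constant $C_1$, a nonempty set $S\subset\mathbb S$ and a family $\mathscr P$ of planes, both of bounded cardinality, with the following property. Let $d=\operatorname{dist}(p,S)\ge C_1^2\eta$ and $p\in N=N(h_{\min\{1,4d\}})$. Then some $P\in\mathscr P$ fits $N[p,d/C_1]$ at scale $d$.*

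### 4.1. Smoothing and monotonicity

In this section we replace $W$ by a smooth average of its images under rotations within distance $h$ of the identity. Properties (W1)–(W3) persist, with radius $2h$ in the lower bound. The first variation is now a smooth function, and (W2) holds with $\|Y\|_\infty$ in place of $\|Y\|_h$.

A *chart* is a central projection $\mathsf x=(w_1,\dots,w_{n+1})/w_0$ in orthonormal coordinates, used on a bounded region. The *stress* of $W$, or of a cluster, is the nonnegative matrix measure
$$\mathsf T=w_0^2\,\dot{\mathsf x}\otimes\dot{\mathsf x}\,W.$$
Its trace is comparable to $\mu$, and equals $(1+O(|\mathsf x|^2))\mu$. Since $w_0^2\dot{\mathsf x}_i=A_iw\cdot t$ for an infinitesimal rotation $A_i$, we have $\int\mathsf T:\nabla Y=\mathcal DW(\sum Y_iA_iw)$. So on balls of radius $O(R)$,
$$\operatorname{div}\mathsf T=\mathsf f,\qquad\|\mathsf f\|_{L^1}\lesssim\delta\lambda R^{-1/2}+\delta^{21/20}R^{-1}=o\big(\sqrt{\eta/R}\big). \tag{4.1}$$

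For a $1$-homogeneous function $\varphi$ which is smooth away from $0$, let $F_\varphi(\rho)=\int_{\partial B_\rho}\nabla\varphi\cdot\mathsf T\mathsf x/\rho$. Write $F=F_{|\cdot|}$. The divergence theorem gives
$$F(\rho)=\frac{\operatorname{tr}\mathsf T(B_\rho)}\rho+o(1),\qquad F_\varphi(\rho')-F_\varphi(\rho)=\int_{B_{\rho'}\setminus B_\rho}D^2\varphi:\mathsf T+o(1).$$
Since $|D^2\varphi:\mathsf T|\le C(\varphi)\,D^2|\mathsf x|:\mathsf T$, we obtain for $\rho<\rho'$, as in [AA],
$$F(\rho)\le F(\rho')+o(1),\qquad|F_\varphi(\rho')-F_\varphi(\rho)|\le C(\varphi)\big(F(\rho')-F(\rho)\big)+o(1). \tag{4.2}$$
Applying this to one cluster and using (W1) gives
$$\mu(N[p,\rho])\gtrsim\rho,\qquad\operatorname{diam}N[p,\rho]\gtrsim\rho\qquad(Ch\le\rho\le cR). \tag{4.3}$$
This holds for every admissible pair, with or without smoothing.

### 4.2. Clusters over an interval

From now until the end of Section 4, $R\ge\delta^{5/6}$ and $h=\max\{h_R,\eta\}$. Put
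$$e(\ell)=\eta+h^2/\ell,\qquad\ell_0=h^2/\eta\ge h.$$

Fix a chart and write $\mathsf x=(s,u)\in\mathbb R\times\mathbb R^n$. A *cluster over* $I\subset(-1,1)$ is a cluster $\mathcal C$ in $\{s\in I,\ |u|<1\}$ which has diameter $O(R)$ and lies in $\{|u|\le\frac12\}$. Its part over $I'\subset I$ is denoted $\mathcal C|I'$. For each $s$ we regard the blocks $\nu=\mathsf T^{ss}$, $j=\mathsf T^{us}$, $\Gamma=\mathsf T^{uu}$ of its stress as measures in $u$. They satisfy
$$\partial_s\nu+\operatorname{div}_uj=\mathsf f^s,\qquad\partial_sj+\operatorname{div}_u\Gamma=\mathsf f^u. \tag{4.4}$$
We only consider clusters for which $\nu_s(\mathbb R^n)$ is bounded by a fixed constant.

An *axis* is an affine function $u=\gamma(s)$ with small coefficients. It determines a plane, with bivector $J_\gamma$ and tilt $\xi_\gamma$. Put $E_\gamma(\mathcal C)=\int_{\mathcal C}\xi_\gamma^2\,dW$. When an axis is given, we replace $u$ by $u-\gamma(s)$. This preserves (4.4), and $E_\gamma\approx\int|u|^2d\mu+\int\operatorname{tr}\Gamma$.

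Let $\omega(s)$ be the flux of $\mathcal C$ through the level $s$, that is, the density in $s$ of $\dot s\,(w\wedge t)\,W$ on $\mathcal C$. Put $\Phi_\gamma(s)=\omega(s)\cdot J_\gamma$. By (W2),
$$|\omega(s)-\omega(s')|=o\big(\sqrt{\eta/R}\big),\qquad|\Phi_\gamma(s)-\Phi_\gamma(s')|\lesssim\frac{\delta\lambda\,E_\gamma(\mathcal C|[s,s'])^{1/2}+\delta^{21/20}}R. \tag{4.5}$$

A *strand of width $b$* is a cluster lying within $b$ of some axis, with $\nu_s(\mathbb R^n)\ge c$ and $h\le b\le c|I|$. Suppose that $\mathcal C$ is a disjoint union of strands of width $b$, with axes $\gamma_i$ and integers $Q_i$ as in (W3). By (3.5) and (4.5), for $s\in\frac12I$,
$$\sum_iQ_i-\Phi_\gamma(s)=\sum_i\Big(\tfrac12Q_i|J_{\gamma_i}-J_\gamma|^2+O\big(\varkappa|J_{\gamma_i}-J_\gamma|+\varkappa^2\big)\Big). \tag{4.6}$$
If $s$ is viewed as time, (4.5) and (4.6) express conservation of momentum and of kinetic energy.

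**Lemma 4.2.** *Let $\mathcal C$ be a cluster over $I$ and let $\gamma$ be an axis.*

* *(a) If $\varphi=\varphi(u)$ and $|\varphi|\le1$, then $|\nu_s(\varphi)-\nu_{s'}(\varphi)|\lesssim\operatorname{Lip}(\varphi)\,\big(|s-s'|\,E_\gamma(\mathcal C|[s,s'])\big)^{1/2}+o(1)$.*
* *(b) Let $p\in\mathcal C$, and suppose that the interval $I'$ of radius $\rho\ge Ch$ about $s(p)$ lies in $I$. If $E_\gamma(\mathcal C|I')\le c\rho$, then $\nu_{s(p)}(B_{C\rho}(u(p)))\ge c$.*
* *(c) Let $\ell=|I|$ and $E=E_\gamma(\mathcal C)$. If $E+h\le c\ell$, then $\mathcal C|\frac9{10}I$ is a union of boundedly many strands. On each of them, $\operatorname{osc}u\lesssim\sqrt{E\ell}+h$ and $|u|\lesssim\sqrt{E/\ell}+h$.*

*Proof.* Part (a) follows from (4.4) and $|j|^2\le\nu\operatorname{tr}\Gamma$.

For (b), use (4.3) and the smallness of the tilt. They show that $\nu$ gives mass $\gtrsim\rho$ to $\mathcal C\cap B_{c\rho}(p)$. So the conclusion holds at some level in $I'$, and (a) transports it to $s(p)$.

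For (c), use (b) with $\rho=C(E+h)$ and then (a). Let $b=C(\sqrt{E\ell}+h)$. For each $p$ over $\frac9{10}I$, the ball $B_b(u(p))$ has $\nu_s$-measure at least $c$ for all $s$. Hence boundedly many balls of radius $2b$ contain all the heights $u(p)$. Group those balls whose doubles overlap. The bound on $|u|$ follows from $\int|u|^2d\mu\lesssim E$. ∎

Let $\varepsilon$ be small and $\Lambda_0\ge1/\varepsilon$ large; both are fixed in Lemma 4.4. A cluster over $I$ is *flat* if $|I|\ge\Lambda_0h$ and
$$E_0(\mathcal C|I')\le\varepsilon|I'|\qquad\text{for all intervals }I'\subset I\text{ with }|I'|\ge\Lambda_0h.$$
Flatness passes to subclusters and to subintervals of length at least $\Lambda_0h$. By Lemma 4.2(c) and (4.6), $\Phi_0=\nu_s(\mathbb R^n)$ is then within $O(\varepsilon)$ of an integer $Q$, the *multiplicity* of $\mathcal C$. The multiplicity is additive. It is positive if $\mathcal C$ has a point at distance at least $\Lambda_0h$ from the ends of $I$. Because of the smoothing, the density of $\mu$ in $s$ on a flat cluster is bounded at that distance from the ends.

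We now introduce the collision functional. Let $\varphi(u)=(h^2+|u|^2)^{1/2}$ and
$$M(s)=\iint\varphi(u-u')\,d\nu_s\,d\nu_s',\qquad M_1(s)=2\iint\nabla\varphi(u-u')\cdot dj_s\,d\nu_s',$$
where primes on measures refer to the variable $u'$. For a flat cluster, away from the ends, (4.4) gives
$$\frac{dM}{ds}=M_1+O\big((h+\operatorname{osc}u)\,|\mathsf f|_s\big),\qquad\frac{dM_1}{ds}=\mathfrak m+O(|\mathsf f|_s). \tag{4.7}$$
Here $|\mathsf f|_s=\int|\mathsf f(s,u)|\,du$ and
$$\mathfrak m(s)=\iint D^2\varphi(u-u'):\big(\Gamma\nu'+\nu\Gamma'-j\otimes j'-j'\otimes j\big).$$
The matrix in parentheses is an integral of tensor squares of $\dot s'\dot u-\dot s\dot u'$. Hence $\mathfrak m\ge0$, and $\mathfrak m$ can only decrease on passing to a subcluster.

### 4.3. Blow-up and tilt estimates

**Lemma 4.3.** *Consider a sequence of clusters over intervals $I$ of length $\ell$, with $E_\gamma(\mathcal C)\lesssim\sigma^2\ell$ and $e(\ell)=o(\sigma^2\ell)$. Assume that $\sigma\to0$, or that the clusters are flat and $\sigma\lesssim1$. Rescale $I$ to $(0,1)$. Along a subsequence:*

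* *(a) Each point of a dense open subset of $(0,1)$ has a neighborhood over which $\mathcal C$ is a union of boundedly many strands of width $o(\sigma\ell)$.*
* *(b) If the clusters are flat and $\int_I\mathfrak m=o(\sigma)$, the same holds over every compact subinterval of $(0,1)$.*

*Proof.* Lemma 4.2(b) applies with $\rho=o(\sigma\ell)$: take $\rho=C(\sigma^2\ell+h)$ in the first case, and $\rho=\Lambda_0h$ with the axis $0$ in the second. By Lemma 4.2(a), away from the ends the heights lie within $O(\sigma\ell)$ of boundedly many constants. We may assume that the differences of these constants are $\gg\sigma\ell$. Treat each group separately: subtract its constant and divide $u$ by $\sigma\ell$.

The rescaled sets converge locally to a closed set $K_\infty\subset(0,1)\times\mathbb R^n$. The measures converge to a weakly continuous family $\nu^\infty_s$, supported on the slices of $K_\infty$. For $(s,u)\in K_\infty$ we have
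$$\nu^\infty_{s'}\big(\overline B_{C|s-s'|^{1/2}}(u)\big)\ge c.$$
So the number of points in a slice is bounded and lower semicontinuous. It is therefore locally constant on a dense open set, where $K_\infty$ is a disjoint union of continuous graphs.

By (4.1), $\|\mathsf f\|_{L^1}=o(\sigma)$. So by (4.4) an isolated part of $K_\infty$ has constant mass and an affine center of mass. The graphs are therefore straight, which proves (a).

For (b), take $(s_*,u_*)\in K_\infty$. Choose a box about it whose lateral boundary avoids $K_\infty$ and whose slice at $s_*$ meets $K_\infty$ only at $u_*$. Apply (4.7) to the subcluster in this box. In the limit, $\iint|u-u'|\,d\nu^\infty_s\,d\nu^\infty_s$, taken over the box, is affine in $s$. It is nonnegative and vanishes at $s_*$, so it vanishes identically. Thus $K_\infty$ is a single straight segment near each of its points. It is therefore a disjoint union of segments over $(0,1)$. ∎

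**Lemma 4.4.** *The constants $\varepsilon$, $\Lambda_0$ and a further constant $\varepsilon'>0$ can be fixed so that the following hold.*

* *(a) If $\mathcal C$ is a cluster over $I$ with $h+\sup_{\mathcal C}|u|\le\varepsilon'|I|$, then $\mathcal C|\frac12I$ is flat.*
* *(b) Let $\mathcal C$ be flat over $I$ with multiplicity $Q$. Suppose $|J_\gamma-J_0|\le\varepsilon^{1/4}$ and $\sup_I|Q-\Phi_\gamma|\le\sigma^2$. Then*
$$E_\gamma(\mathcal C|I')\lesssim\sigma^2|I'|+e(|I'|)\quad\text{if }3I'\subset I,\ |I'|\ge\Lambda_0h;\qquad E_\gamma(\mathcal C)\lesssim\sigma^2R+\delta^{1/2}. \tag{4.8}$$

*Proof.* We first show that there are $\varepsilon_0>0$ and $C$ with the following property. If $\mathcal C$ is a cluster over $2I'$, $\ell=|I'|$ and $E_\gamma(\mathcal C)\le\varepsilon_0\ell$, then
$$E_\gamma(\mathcal C|I')\le\tfrac1{100}E_\gamma(\mathcal C)+C\Big(\ell\sup_{2I'}\operatorname{dist}(\Phi_\gamma,\mathbb Z)+e(\ell)\Big). \tag{4.9}$$
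Otherwise there is a sequence with $\sigma^2:=E_\gamma(\mathcal C)/\ell\to0$, for which the last parenthesis is $o(\sigma^2\ell)$ and $E_\gamma(\mathcal C|I')\ge\sigma^2\ell/100$. By (4.6), all the strands given by Lemma 4.3(a) satisfy $|J_{\gamma_i}-J_\gamma|=o(\sigma)$. Hence $|u|=o(\sigma)$ over a dense set of levels, and by Lemma 4.2 over all of $I'$.

Moreover, in each group the limiting second moment $\int|u|^2d\nu^\infty_s$ is locally constant on a dense open set. By (4.4) its second derivative is twice the limit of the rescaled measures $\operatorname{tr}\Gamma$, so it is convex. It is therefore constant, and $\operatorname{tr}\Gamma$ has mass $o(\sigma^2\ell)$ over $I'$. This gives $E_\gamma(\mathcal C|I')=o(\sigma^2\ell)$, a contradiction.

Now fix $\varepsilon$ with $\sqrt\varepsilon\ll\varepsilon_0$, then $\Lambda_0\gg1/\varepsilon$, then $\varepsilon'\ll1/\Lambda_0$.

In case (a), (W3) and (4.5) give $E_0(\mathcal C|\frac45I)\lesssim\varepsilon'|I|$ and $\operatorname{dist}(\Phi_0,\mathbb Z)\lesssim\varepsilon'$. Iterate (4.9) along concentric intervals, starting from a length comparable to $|I|$. The bound $E_0\le\varepsilon\ell$ is preserved as long as $\ell\ge\Lambda_0h$.

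In case (b), flatness gives $E_\gamma(\mathcal C|I')\lesssim\sqrt\varepsilon|I'|$, so (4.9) applies. Let $A$ be the supremum of $E_\gamma(\mathcal C|I')/(\sigma^2|I'|+e(|I'|))$ over the intervals in (4.8). The ratio is bounded when $|I'|\le4\Lambda_0h$. Otherwise $2I'$ is covered by eight such intervals of length $|I'|/4$. So (4.9) gives $A\le\frac{32}{100}A+C$.

Finally, a Whitney decomposition of $I$ gives $E_\gamma(\mathcal C)\lesssim\sigma^2R+\eta|\log\delta|+h$. ∎

### 4.4. Splitting

For a flat cluster of multiplicity $Q$, let $\gamma$ attain the minimum in
$$\sigma^2=\frac\eta R+\min_{|J_\gamma-J_0|\le\varepsilon^{1/4}}\ \sup_I|Q-\Phi_\gamma|. \tag{4.10}$$
Suppose $|J_{\gamma'}-J_\gamma|\lesssim\sigma$. By (4.5) and (4.8), for any subcluster over any subinterval,
$$\operatorname{osc}\Phi_{\gamma'}\lesssim\frac{\delta\lambda(\sigma^2R+\delta^{1/2})^{1/2}+\delta^{21/20}}R=o(\sigma^2). \tag{4.11}$$
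We say that $\mathcal C$ *splits* over $I'$ if $\mathcal C|I'$ is the disjoint union of two clusters of positive multiplicity.

**Lemma 4.5.** *If $\mathcal C$ is flat over $I$ and $Q\geq1$, then $I$ can be divided into boundedly many intervals such that, over each one, either $\mathcal C$ splits or the interval has length $O(\eta/\sigma^2+h/\sigma)$.*

*Proof.* Put $\ell_*=\Lambda(\eta/\sigma^2+h/\sigma)$, with $\Lambda$ large. Then $e(\ell_*)\le2\sigma^2\ell_*/\Lambda$. We may assume $|I|\ge20\ell_*$.

By (4.8), within $2\ell_*$ of each end of $I$ there is a level at which $|M_1|\lesssim\sigma$. By (4.7), $\int\mathfrak m\lesssim\sigma$ between these levels. So that range can be cut into $O(\Lambda)$ intervals $I'$ with $\int_{I'}\mathfrak m\le\sigma/\Lambda$.

It suffices to show that, for a suitable constant $\Lambda$, $\mathcal C$ splits over each such $I'$ of length at least $20\ell_*$, after removing $5\ell_*$ from both ends.

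If not, there is a sequence of counterexamples with $\Lambda\to\infty$. In particular $\eta/R=o(\sigma^2)$. Cover the shortened interval by intervals $I_1,I_2,\dots$ of length $\ell_*$, with consecutive ones overlapping by half. Apply Lemma 4.3(b) on $3I_l$. It shows that $\mathcal C|2I_l$ is a union of boundedly many strands of width $o(\sigma\ell_*)$. This is uniform in $l$, since the lemma applies to any sequence of indices. Call $J_{\gamma_i}$ the *direction* of a strand. By (4.6), all directions are $J_\gamma+O(\sigma)$ and $J_0+O(\sqrt\varepsilon)$.

Group the strands over $I_1$ according to the limit of $(J_{\gamma_i}-J_\gamma)/\sigma$, and pick an axis $\gamma^a$ in each group. There are at least two groups. Otherwise (4.6) and (4.11) would give $\sup_I|Q-\Phi_{\gamma^1}|=o(\sigma^2)$, contradicting (4.10). The directions $J_{\gamma^a}$ are $c\sigma$-separated. The $a$-th group, of multiplicity $Q^a$, satisfies
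$$Q^a-\Phi_{\gamma^a}=o(\sigma^2). \tag{4.12}$$

Suppose that the groups have been extended to a partition of $\mathcal C|(I_1\cup\dots\cup I_l)$ into clusters, each of which is a union of strands over $I_l$. By (4.11), the estimate (4.12) holds over $I_l$, uniformly in $l$. By (4.6), every strand of the $a$-th group over $I_l$ then has direction $J_{\gamma^a}+o(\sigma)$.

Suppose that a strand over $2I_l$ and one over $2I_{l+1}$ share a point over $I_l\cap I_{l+1}$. Their intersection has positive multiplicity, so it meets every level of $2I_l\cap2I_{l+1}$. Hence their directions differ by $o(\sigma)$. Each strand over $I_{l+1}$ therefore meets exactly one group, and the partition extends to $I_{l+1}$. By induction $\mathcal C$ splits, a contradiction. ∎

### 4.5. Proof of Proposition 4.1

Call a (sequence of) sets $G\subset\mathbb S$ *resolved* if there are a constant $C_1$ and boundedly many points $S$ and planes $\mathscr P$ with the following property. Whenever $p\in G\cap N$ and
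$$C_1\ell_0\le\rho\le C_1^{-1}\min\{\operatorname{dist}(p,S),R\},$$
some $P\in\mathscr P$ fits $N[p,\rho]$ at scale $\rho$. Finite unions of resolved sets are resolved.

**Step 1: a flat cluster, with $\Lambda_0h$ removed at each end, is resolved.** Apply Lemma 4.5. Wherever the cluster splits, apply it again to both parts. The multiplicity decreases each time, so we finish with boundedly many clusters and cut levels.

Note that $h/\sigma$ is the geometric mean of $\eta/\sigma^2$ and $\ell_0$. So each final cluster has length $O(\ell_0)$ or $O(\eta/\sigma^2)$. In the second case (4.8) gives $E_\gamma\lesssim\eta$ over its interior subintervals of length at least $\Lambda_0\ell_0$. Let $\mathscr P$ consist of the planes of these axes $\gamma$.

At each cut level $s_*$, including the two ends, Lemma 4.2(b) shows that the slice of the original cluster is covered by boundedly many balls of radius $O(h)$. Let $S$ be the set of their centers. By Lemma 4.2(a),(b), every point $p$ of the cluster satisfies $\operatorname{dist}(p,S)\lesssim|s(p)-s_*|+h$.

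Hence, for $C_1$ large and $p,\rho$ as above, $s(p)$ is at distance at least $100\rho$ from all cut levels. Lemma 4.2(c), applied to the final cluster containing $p$ on an interval of length $20\rho$, shows that its plane fits.

**Step 2: blow-up limits are nets.** Rescale $W$ about points $p_k$ by radii $\rho_k$ with $h\ll\rho_k\lesssim R$. By (W2) and (4.3), a limit is a stationary $1$-varifold, in Euclidean space or in a sphere, with density bounded below. The sets $N$ converge locally to its support.

The limit is rectifiable by [Al1]. Applying (W3) near a point with a tangent line shows that the density there is an integer. By [AA], a stationary integral $1$-varifold is locally a finite union of geodesic segments. Thus all densities lie in $\frac12\mathbb Z$. By the balancing condition, the edges at a true vertex of density $\vartheta$ have multiplicity at most $\vartheta-\frac12$.

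**Step 3: balls of radius $O(R)$ are resolved.** We show that $B_{\rho_k}(p_k)$ is resolved, by induction on the largest density of the limit in the closed unit ball. If the limit does not meet that ball there is nothing to prove. Near regular points of the limit, Lemma 4.4(a) and Step 1 apply. It remains to resolve a neighborhood of each of the finitely many vertices.

Fix a vertex of density $\vartheta$, and a small closed ball about it which contains no other vertex. Let $\rho_k'$ be the infimum of the radii $\rho\ge h$ such that $F(\rho)\ge2\vartheta-\frac12$ in the chart centered at some point of the corresponding ball in $\mathbb S$. Choose such a point $p_k'$ for a radius at most $2\rho_k'$. Then $\rho_k'=o(\rho_k)$, and by (4.2) the rescaled points $p_k'$ converge to the vertex.

For each fixed $\Lambda$, the ball $B_{\Lambda\rho_k'}(p_k')$ is resolved. If $\rho_k'\lesssim h$, take $S=\{p_k'\}$. Otherwise, by the choice of $\rho_k'$, the limit at $(p_k',\rho_k')$ has all densities at most $\vartheta-\frac12$, and the induction applies.

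Now take a limit about $p_k'$ at scales $\rho_k'\ll\rho_k''\ll\rho_k$. Its density ratios at the origin lie in $[\vartheta-\frac14,\vartheta]$, and its density there lies in $\frac12\mathbb Z$. So it is a cone of density $\vartheta$. By (4.2), the values $F_\varphi$, which determine this cone, do not depend on the intermediate scales chosen.

Hence, for $\Lambda$ large, the part of $N$ in $\{\Lambda\rho_k'<|w-p_k'|<\rho_k/\Lambda\}$ lies in arbitrarily narrow cones about finitely many fixed rays. By Lemma 4.4(a) on overlapping dyadic intervals, the part near each ray is a flat cluster over a slightly smaller range. Step 1 resolves it, and the induction is complete.

**Step 4: joining the scales.** Use Step 3 with $R=R^{(i)}=\delta^{i/6}$, for $i=0,\dots,5$. For $i\le4$ we have $\ell_0=o(R^{(i+1)})$, and for $i=5$ we have $\ell_0=\eta$.

Let $S_0$ be a nonempty set resolving $\mathbb S$ for $i=0$. Given $S_{i-1}$, resolve its $R^{(i)}$-neighborhood with $R=R^{(i)}$. There are boundedly many new points. So there is $d_i\in[cR^{(i)},R^{(i)}/20]$ such that none of them has distance in $[d_i,10d_i]$ from $S_{i-1}$. Form $S_i$ by adding to $S_{i-1}$ those at distance less than $d_i$.

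Take $S=S_5$, and let $\mathscr P$ consist of all the planes found. Put $d_0=2$ and $d_6=0$. If $d_{i+1}<\operatorname{dist}(p,S)\le d_i$, then $p$ lies in the set resolved at stage $i$, and every point discarded at that stage is farther from $p$ than $S$ is. Since $N(h)$ increases with $h$, stage $i$ gives the conclusion at $p$. ∎

## 5. Reduction to finite dimensions and proof of Theorem 2.1

### 5.1. Gates and cells

Let $R_j=2^{-j}$ for $0\le j\le j_*$, where $R_{j_*}\in[\Lambda\eta,2\Lambda\eta)$. The large constant $\Lambda$ is fixed after the constants $c_1,c_2$ below. Let $W_j,\mu_j,N_j$ be the objects of Section 3, without smoothing, for $(R_j,h_{R_j})$. Put $N_{-1}=N_0$ and
$$\sigma_j=\sqrt{\eta/R_j},\qquad\varrho(w)=\Big(\sum_{o\in S}|w-o|^{-2}\Big)^{-1/2}.$$
Then $\varrho\approx\operatorname{dist}(\cdot,S)$, $|\nabla\varrho|\lesssim1$ and $|\nabla^2\varrho|\lesssim1/\varrho$.

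By (4.3) and (W1), the set $N_{j-1}\cap\{R_j<\varrho<5R_j\}$ is covered by boundedly many of the local components in Proposition 4.1. If planes $P,P'$ fit local components about a common point, then $|P-P'|\lesssim\sigma_j$, by the diameter bound in (4.3). So each connected subset of this set is fitted at scale $R_j$ by a single $P\in\mathscr P$. Rotating $P$ by $O(\sigma_j)$, we see that such a subset lies within $O(\sigma_jR_j)$ of a great circle. Boundedly many circles suffice for each $j$.

We can choose $\varrho_j\in[3R_j,4R_j]$ so that, along these circles, $|\varrho'|\ge c_1$ wherever $|\varrho-\varrho_j|\le c_1^2R_j$. Indeed, divide the relevant parts of the circles into $O(1/c_1)$ arcs of length $c_1R_j$. An arc containing a point with $|\varrho'|<c_1$ has image of length $O(c_1^2R_j)$, so these images can be avoided when $c_1$ is small.

Fix $c_2\ll c_1^2$ and put
$$G_j=\{\varrho_{j+1}-c_2R_{j+1}<\varrho<\varrho_j+c_2R_j\},\qquad N^*=\bigcup_{0\le j<j_*}(N_j\cap G_j).$$

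* A *gate* of level $j$, for $1\le j\le j_*$, is a component of $N_{j-1}\cap\{|\varrho-\varrho_j|<c_2R_j\}$ which meets $\{|\varrho-\varrho_j|\le c_2R_j/2\}$.
* A *cell* of level $j$, for $0\le j<j_*$, is a component of $N^*\cap G_j$ which contains a gate or meets $N_j\cap\{\varrho_{j+1}\le\varrho\le\varrho_j\}$.

By (4.3) there are boundedly many gates and cells of each level. A gate $g$ of level $j$ lies in one cell $\Omega^-(g)$ of level $j-1$. If $j<j_*$, it also lies in one cell $\Omega^+(g)$ of level $j$. For $\Lambda$ large, $g$ lies within $O(\sigma_jR_j)$ of a single arc, in a plane $P_g$, which crosses $\{\varrho=\varrho_j\}$ transversally.

Let $\chi_0=1$. For $j\ge1$, start with a smooth monotone function of $\varrho$ equal to $1$ for $\varrho\le\varrho_j-c_2R_j/4$ and to $0$ for $\varrho\ge\varrho_j+c_2R_j/4$. On each gate, replace it by its composition with the projection onto the arc, interpolating by the cutoff $\zeta$ of $N_{j-1}$. This changes it by $O(\sigma_j)$.

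The resulting function $\chi_j$ depends only on $s_{P_g}$ on $g\cap N_{j-1}^-$. Its gradient is $O(1/R_j)$ on $N^-_{j-1}$ and $O(\delta^{-1/10}/R_j)$ everywhere. So (W4) gives
$$\int\chi_j\,d(\mu_{j-1}-\mu_j)=O(\eta). \tag{5.1}$$
For a cell of level $j$, put $\chi_\Omega=(\chi_j-\chi_{j+1})\mathbf 1_\Omega$.

Orient $P_g$ so that $\chi_j$ increases. Let $p_g$ be the point of the arc whose angle is the mean of $s_{P_g}$ with respect to $d\chi_j$. Define
$$\omega_g=\int_g\dot\chi_j\;w\wedge t\,dW_{j-1},\qquad\omega_g'=\int_g\dot\chi_j\;w\wedge t\,dW_j.$$

**Lemma 5.1.** *Both fluxes satisfy (3.5), with $\varkappa\lesssim\sigma_j$ and with the same integer $Q_g$. If $A$ is skew, $|A|\lesssim1$, and $|Aw|\lesssim R_j$ on $g$, then $(\omega_g-\omega_g')\cdot A=O(\eta)$.*

*Proof.* Omit the indices $j$ and $g$. By (W4) with $\varphi=\chi'(s)\zeta\mathbf 1_g$, the two integers differ by $O(1/\Lambda+\delta^{3/10})$. So they are equal.

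Decompose $A$ into a multiple of $J_P$, a skew matrix on $P^\perp$, and terms $\mathsf e\wedge\mathsf n$ with $\mathsf e\in P$ and $\mathsf n$ in an orthonormal basis of $P^\perp$. The coefficient of $J_P$ is $O(R)$, so (3.5) handles the first part. The second part contributes at most $C\int|\chi'|\,|u_P|\,\xi_P\lesssim\eta$ to each flux.

For $A=\mathsf e\wedge\mathsf n$, put $u=\mathsf n\cdot w$ and $a(s)=\mathsf e\cdot Pw/|Pw|$. Then $|a|\lesssim R$ on $g$. By (1.2),
$$\dot\chi\,(Aw\cdot t)=\chi'a\,\dot s\dot u-\chi'a'u+O(\xi_P^2)=\partial_t(\chi'au)\,(J_Pw\cdot t)-b(s)u+O(\xi_P^2),$$
where $b=(\chi'a)'+\chi'a'$. By (3.4), each flux paired with $A$ equals $-\int_gb(s)u\,d\mu+O(\eta)$, for the corresponding $\mu$. We have $|b|+R|b'|\lesssim1/R$ and $|u|\lesssim\sigma R\lesssim\delta^{-1/10}h_R$. So (W4), applied to $b(s)u\,\zeta\mathbf 1_g$, completes the proof. ∎

### 5.2. The length function

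Write $\mathscr P=\{P_1,P_2,\dots\}$, with arbitrary orientations, and abbreviate $J_a,s_a,u_a$. Let $\sim_j$ be the equivalence relation generated by $|P_a-P_b|\le C\sigma_j$. Take $C$ so large that the planes fitting the two cells at a gate of level $j$ are related. Give each cell $\Omega$ of level $j$ a *label* $a(\Omega)$, namely the least index in the $\sim_j$-class of its plane. The plane $P_{a(\Omega)}$ still fits $\Omega$. By (W3),
$$\int_{\operatorname{spt}\chi_\Omega}\xi_{P_{a(\Omega)}}^2\,dW_j\lesssim\eta. \tag{5.2}$$

The relations $\sim_j$ become coarser as $j$ grows, so they change boundedly many times. Call a gate *marked* if it has level $j_*$ or if its two cells have different labels. Then **there are boundedly many marked gates.**

For a gate $g\subset\Omega$, put $\epsilon_{\Omega g}=1$ if $J_{a(\Omega)}$ points out of $\Omega$ at $g$, and $\epsilon_{\Omega g}=-1$ otherwise. By (3.4) for $\chi_\Omega$, together with (3.5), the integer $\sum_g\epsilon_{\Omega g}Q_g$ is $O(1/\Lambda)$. So
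$$\sum_{g\subset\Omega}\epsilon_{\Omega g}Q_g=0. \tag{5.3}$$

**Lemma 5.2.** *Modulo $2\pi$,*
$$L=\sum_\Omega\sum_{g\subset\Omega}\epsilon_{\Omega g}Q_g\,s_{a(\Omega)}(p_g)+O(\eta|\log\delta|). \tag{5.4}$$

*Proof.* By (5.1) and $\int\chi_{j_*}d\mu_{j_*}\lesssim\eta$,
$$L=\sum_j\ \sum_{\Omega\text{ of level }j}\int\chi_\Omega\,d\mu_j+O(\eta|\log\delta|).$$
Fix $\Omega$ with label $a$. Suppose first that $s_a$ has a continuous branch on $\Omega$. By (5.3) we may subtract a constant so that $|s_a|\lesssim R_j$. By (1.2), (5.2), and (3.4) for $s_a\chi_\Omega$,
$$\int\chi_\Omega\,d\mu_j=-\int s_a\,\dot\chi_\Omega\,(J_aw\cdot t)\,dW_j+O(\eta).$$
On a gate $g$ we have $s_a-s_a(p_g)=\pm(s_{P_g}-s_{P_g}(p_g))+O(\eta)$. Indeed, the difference has derivative $O(\sigma_j^2)$ along the arc and $O(\sigma_j)$ across it. So by (W3) and the choice of $p_g$, the gate contributes $\epsilon_{\Omega g}Q_gs_a(p_g)+O(\eta)$.

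If $\Omega$ winds around its circle, then $R_j\approx1$. Since $c_2$ is small, we can cut $\Omega$ open with one more cutoff, away from the sets defining its gates. By (3.5) this adds $2\pi$ times an integer, up to $O(\eta)$. ∎

The unmarked gates cancel in (5.4). Let $\mathcal T$ be the list consisting of $S$ and the points $p_g$ of the marked gates. Consider
$$\mathbf x=\big((p)_{p\in\mathcal T},(P_a)_a\big),$$
a point in a product of spheres and oriented Grassmannians. The sum in (5.4) has the form $\sum n_{ap}\,s_a(p)$, with bounded integers $n_{ap}$. By (5.3), $\sum_pn_{ap}=0$, so the sum does not depend on the origins of the angles. Also $|u_a(p)|\le\frac12$ whenever $n_{ap}\ne0$.

Along a subsequence, the product manifold and the $n_{ap}$ are fixed, and $\mathbf x\to\mathbf x_\infty$. Let $f$ be an analytic branch of the sum near $\mathbf x_\infty$, minus its value at $\mathbf x_\infty$. Since $L\to2\pi\theta$,
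$$L-2\pi\theta=f(\mathbf x)+O(\eta|\log\delta|). \tag{5.5}$$

### 5.3. First variation of the length function

Let $v$ be a tangent vector at $\mathbf x$, and denote derivatives along $v$ by primes. We call $v$ *tame* if $|v|\lesssim1$ and $|G'|\lesssim|G|$ for each of the functions
$$G=p-\tilde p,\qquad P_a-P_b,\qquad P_a^\perp p,\qquad P_a^\perp(p-\tilde p)\qquad(p,\tilde p\in\mathcal T). \tag{5.6}$$

**Proposition 5.3.** *If $v$ is tame, then $|Df(v)|\lesssim(\eta+\delta\lambda|v|^{1/2})\,|\log\delta|$.*

*Proof.* We assign an infinitesimal rotation to each cell, and test each $W_j$ with the part of this motion which lives at scale $R_j$.

**Step 1: the rotations.** The skew matrix $B_a=P_a'P_a-P_aP_a'$ satisfies $P_a'=B_aP_a-P_aB_a$. By tameness, $|B_a-B_b|\lesssim|P_a-P_b|$. For $p\in\mathcal T$,
$$P_a^\perp(p'-B_ap)=(P_a^\perp p)'-B_aP_a^\perp p.$$
By tameness and Lipschitz extension, this equals $G_a(P_a^\perp p)$ for a map $G_a:P_a^\perp\to P_a^\perp$ with $G_a(0)=0$. Likewise $p'=\Xi(p)$ for a map $\Xi$ on $\mathbb S$. These maps can be chosen with Lipschitz constant $O(1)$ and size $O(|v|)$. Put
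$$Z_a(w)=P_a(\Xi(w)-B_aw)+G_a(P_a^\perp w),\qquad A_a(w)=B_a+w\wedge Z_a(w),\qquad\beta_a=Z_a\cdot\nabla s_a.$$
For $p\in\mathcal T$ we have $Z_a(p)=p'-B_ap$, and hence $A_a(p)p=p'$. It follows that
$$Df(v)=\sum_\Omega\sum_{g\subset\Omega}\epsilon_{\Omega g}Q_g\,\beta_{a(\Omega)}(p_g). \tag{5.7}$$

For each cell choose $p_\Omega\in\Omega$, and put $A_\Omega=A_{a(\Omega)}(p_\Omega)$. For $j\ge1$, each component of $\{\varrho<\varrho_j+c_2R_j\}$ lies within $O(R_j)$ of some $o\in S$. Let $\bar A_j$ be the locally constant matrix equal to $o\wedge o'$ on that component, and let $\bar A_0=0$.

All these matrices are $O(|v|)$. Within distance $O(R_j)$ of $o$, each of those belonging to the levels $j-1,j,j+1$ maps $w$ to $o'+O(R_j)$. For a gate of level $j_*$, we let $A_{\Omega^+(g)}$ denote the value of $\bar A_{j_*}$ on $g$.

**Step 2: stationarity.** For $0\le j<j_*$ let
$$Y_j=\Big(\sum_{\Omega\text{ of level }j}\chi_\Omega A_\Omega+\chi_{j+1}\bar A_{j+1}-\chi_j\bar A_j\Big)w.$$
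Near $\operatorname{spt}\mu_j$ the coefficients add up to zero. So $|Y_j|\lesssim\min\{R_j,|v|\}$ and $|\nabla Y_j|\lesssim1$ there. The support of $Y_j$ has $\mu_j$-mass $O(R_j)$. By (W2),
$$|\mathcal DW_j(Y_j)|\lesssim\delta\lambda R_j^{-1/2}\min\{R_j,|v|\}+\eta\le\delta\lambda|v|^{1/2}+\eta.$$
Rotations have no tangential divergence, so only the gates contribute:
$$\mathcal DW_j(Y_j)=\sum_{g\text{ of level }j}\omega_g'\cdot(A_{\Omega^+(g)}-\bar A_j)+\sum_{g\text{ of level }j+1}\omega_g\cdot(\bar A_{j+1}-A_{\Omega^-(g)}).$$
Summing over $j$ and using Lemma 5.1,
$$\Big|\sum_g\omega_g\cdot(A_{\Omega^+(g)}-A_{\Omega^-(g)})\Big|\lesssim(\eta+\delta\lambda|v|^{1/2})\,|\log\delta|. \tag{5.8}$$

**Step 3: evaluation.** Let $g\subset\Omega$ and $a=a(\Omega)$, and write $R,\sigma$ for the parameters of the level of $g$. The points $p_\Omega$ and $p_g$ are $O(R)$ apart. At these points $u_a=O(\sigma)$, and the two values of $u_a$ differ by $O(\sigma R)$.

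The $J_a$-component of $w\wedge Z_a$ is $(1-|u_a|^2)\beta_a$. The remaining part is
$$P_aw\wedge G_a(u_a)+u_a\wedge Z_a.$$
Hence $A_\Omega-A_a(p_g)$ has $J_a$-component $\beta_a(p_\Omega)-\beta_a(p_g)+O(\sigma^2R)$, which is $O(R)$, and its remaining part is $O(\sigma R)$. Since $\sigma^2R=\eta$, (3.5) gives, for $\Omega=\Omega^\pm(g)$,
$$\pm\,\omega_g\cdot(A_\Omega-A_a(p_g))=\epsilon_{\Omega g}Q_g\big(\beta_a(p_g)-\beta_a(p_\Omega)\big)+O(\eta). \tag{5.9}$$

It remains to compare the two sides of a marked gate. Suppose that its cells have labels $a\ne b$, and put $A=A_a(p_g)-A_b(p_g)$. Then $Ap_g=0$ and $|A|\lesssim|B_a-B_b|\lesssim\sigma$. For $w\in g$, the distance from $p_g$ to $\operatorname{span}(w,t)$ is $O(R(\sigma+\xi_{P_g}))$. Since $At\cdot t=0$, it follows that $|Aw\cdot t|\lesssim\sigma R(\sigma+\xi_{P_g})$. Thus $\omega_g\cdot A=O(\eta)$.

At a gate of level $j_*$, the matrix $A=A_a(p_g)-\bar A_{j_*}$ satisfies $|Aw|\lesssim R_{j_*}\lesssim\eta$ on $g$. Again $\omega_g\cdot A=O(\eta)$.

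Now sum (5.9). The terms $\beta_a(p_\Omega)$ cancel by (5.3). By (5.7), the sum in (5.8) equals $Df(v)+O(\eta|\log\delta|)$. ∎

### 5.4. Conclusion

By (2.1), (W5) and (5.5), we have $|f(\mathbf x)|\ge\delta^{1+1/k}\gg\eta|\log\delta|$. Apply Lemma 2.3 to $f$ and the components of the functions (5.6). We obtain a tame $v$ with $Df(v)=f(\mathbf x)$ and $|v|\lesssim|f(\mathbf x)|^c$, where $c>0$ is independent of $k$. Proposition 5.3 gives
$$\delta^{(1+1/k)(1-c/2)}\le|f(\mathbf x)|^{1-c/2}\lesssim\delta\lambda|\log\delta|=\delta^{1-o(1)}.$$
This is false for large $k$, and Theorem 2.1 is proved. ∎

# Part 2. Uniqueness of tangent cones

## 6. Proof of Theorem 1.2

The statement is local, so we may assume $|H|\le1$ and consider points in a compact subset of the support.

### 6.1. Reduction to one density

A stationary integral cone with $m-2$ directions of invariance satisfies, after a rotation, the integral hypothesis of Theorem 2.1 for every $\delta>0$. If its density is within $\varepsilon_*$ of $\theta$, it therefore equals $\theta$. Since $\theta>0$ is arbitrary and densities are at least $1$, **the densities of such cones form a closed discrete set.**

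By Almgren's stratification theorem (see [Wh2]), the points at which no tangent cone has $m-2$ directions of invariance form a set of dimension at most $m-3$. This set is empty if $m=2$. So it suffices to treat the points of one fixed density $\theta$. Let $\alpha$ be the corresponding exponent in Theorem 2.1.

### 6.2. Pinched scales

Fix a small $\beta\le\frac1{100}$ and put
$$r_j=\beta^j,\qquad a_j(p)=e^{2r_j}\Theta(V,p,r_j)-\theta,\qquad D_j(p)=a_{j-1}(p)-a_j(p).$$
By the monotonicity formula, $a_j(p)$ is positive and decreases to $0$, and
$$D_j(p)\gtrsim r_j+r_j^{-m-2}\int_{B_{15r_j}(p)}|(X-p)^\perp|^2\,d\|V\|. \tag{6.1}$$
After a countable decomposition, we may restrict to a set $F$ on which, for all $j\ge j_0$, the numbers $a_{j-1}$ are as small as we wish and the mass ratios in $B_{10r_j}$ are at most $\theta+1$.

Call $j$ *pinched* for $p$ if $D_j(p)\le c_*\,a_j(p)^{2/(1+\alpha)}$, where $c_*=c_*(\beta,m,n,\theta)$ is small.

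**Lemma 6.1.** *Let $j\ge j_0$. In any ball of radius $r_j$, the points of $F$ for which $j$ is pinched lie within $\beta r_j$ of an affine subspace of dimension $m-3$. If $m=2$ there are no such points.*

*Proof.* Otherwise there are $m-1$ such points $p_i$, each at distance at least $\beta r_j$ from the affine span of the preceding ones. Let $p$ be the one with the largest $a_j$. Every unit vector $e$ parallel to their span satisfies
$$|e^\perp|\le C(\beta)\,r_j^{-1}\sum_i|(X-p_i)^\perp|.$$
By (6.1), Theorem 2.1 applies to $V$ rescaled about $p$ by $r_j$, with $\delta^2=C(\beta)\sum_iD_j(p_i)$. Hence
$$a_j(p)\le\delta^{1+\alpha}+Cr_j\le C(\beta)\,c_*^{(1+\alpha)/2}\,a_j(p).$$
This is false for small $c_*$. ∎

### 6.3. The covering argument

Put $\varsigma=(1-\alpha)/(1+\alpha)$. If $i$ is not pinched, then $a_{i-1}\ge a_i(1+c_*a_i^\varsigma)$, and so $a_i^{-\varsigma}-a_{i-1}^{-\varsigma}\ge c$. Thus at most $Ca_j^{-\varsigma}$ indices in $[j_0,j]$ are not pinched. Let
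$$F_j=\{p\in F:\ a_j(p)\ge j^{-1-\alpha}\}.$$
For $p\in F_j$, at most $Cj^{1-\alpha}$ indices in $[j_0,j]$ are not pinched. If $m=2$, Lemma 6.1 shows that $F_j$ is empty for large $j$.

Let $m\ge3$. Divide $F_j$ into at most $2^j$ classes according to the set of pinched indices. Cover each class successively by balls of radii $r_{j_0},\dots,r_j$. At a pinched index, the number of balls is multiplied by at most $C_0\beta^{3-m}$. At any other index it is multiplied by at most $C_0\beta^{-m-n}$. Here $C_0=C_0(m,n)$.

So $F_j$ is covered by $(2C_0\beta^{3-m})^je^{o(j)}$ balls of radius $r_j$. Consequently
$$\dim_{\mathcal H}\Big(\limsup_jF_j\Big)\le m-3+\frac{\log(2C_0)}{|\log\beta|}.$$
Outside $\limsup_jF_j$, the first estimate in (1.1) holds by monotonicity. The set of points of density $\theta$ where that estimate fails does not depend on $\beta$. Letting $\beta\to0$ shows that its dimension is at most $m-3$.

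### 6.4. Convergence

Suppose that the first estimate in (1.1) holds at $p=0$. By the Cauchy–Schwarz inequality,
$$\sum_{2^l<j\le2^{l+1}}D_j^{1/2}\le2^{l/2}a_{2^l}^{1/2}\lesssim2^{-l\alpha/2}.$$
So $\sum_jD_j^{1/2}<\infty$. Together with (6.1), this gives the second estimate in (1.1).

For $\varphi\in C_c^1(\mathbb R^{m+n})$, testing the first variation with $\varphi(X/r)X$ gives
$$\Big|\frac d{dr}\,r^{-m}\int\varphi(X/r)\,d\|V\|\Big|\lesssim1+r^{-m-2}\int_{B_{Cr}}|X^\perp|\,d\|V\|.$$
By (1.1), the right side is integrable near $r=0$. So the weights of the rescaled varifolds converge. Tangent cones are integral, hence determined by their weights, and the tangent cone is unique. ∎

## 7. Proof of Theorem 1.1 and Corollary 1.3

The varifold of $T$ is integral and has locally bounded mean curvature in $\mathbb R^{m+n}$, and the blow-up limits of $T$ are cones mod$(q)$ [DHMS]. Let $Z$ be given by Theorem 1.2, and suppose that $0\in\operatorname{spt}^q(T)\cap U\setminus Z$.

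The radial projection $\pi(X)=X/|X|$ has $m$-dimensional Jacobian $|X^\perp|/|X|^{m+1}$ on $T$. For a.e. $r'<r$,
$$\partial\,\pi_\sharp\big(T\llcorner(B_r\setminus B_{r'})\big)=\pi_\sharp\partial(T\llcorner B_r)-\pi_\sharp\partial(T\llcorner B_{r'})\quad\text{mod}(q).$$
By (1.1), the rescaled slices $\pi_\sharp\partial(T\llcorner B_r)$ are therefore Cauchy in the flat distance mod$(q)$ as $r\downarrow0$. As in [Wh1], every tangent cone is the cone over their limit. This proves Theorem 1.1.

The same argument with integer coefficients proves Corollary 1.3(ii). Part (i) is the case $m=2$ of Theorem 1.2, since Almgren minimal sets induce stationary integral varifolds. Part (iii) is the discreteness shown in Section 6.1, applied to the cones over the nets. ∎
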